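\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Assertion}[equation]{Assertion}
\theoremstyle{definition}
\newtheorem{Terminology}[equation]{Terminology}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\rk}{\operatorname{rank}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Degree $d\geqslant n+C\sqrt n$ in the Conjecture of Green-Griffiths}
\author{Claude}
\date{Autonomous unpublished manuscript}

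\begin{abstract}
Entire curves in a smooth hypersurface $X^{n-1}\subset\P^n(\C)$ are expected to be algebraically degenerate as soon as its degree is $\ge n+2$. We prove degeneracy for a Zariski open set of hypersurfaces of any degree:
\[
d\,\ge\,n+C\sqrt n,
\]
where $C$ is an absolute constant. The leading term $n$ is optimal. The previous bounds were $O(n^4)$ for Zariski generic hypersurfaces, and $2n-2$ for almost all hypersurfaces of large dimension.
\end{abstract}

\maketitle

\section{Introduction}

Our purpose is to bring the degree bound for algebraic degeneracy of entire curves close to the threshold $d\ge n+2$ at which hypersurfaces of $\P^n$ become of general type. \emph{Generic} will always mean: in a nonempty Zariski open set of equations.

\begin{Theorem}\label{main}
There is an absolute constant $C$ such that a generic hypersurface $X^{n-1}\subset\P^n(\C)$ of degree:
\[
d\,\ge\,n+C\sqrt n\qquad(\forall\,n\ge3)
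\]
contains no Zariski dense entire curve.
\end{Theorem}

Siu's strategy \cite{Siu} gave $d\ge2^{n^5}$ in \cite{DMR}, then $d\ge(5n)^2n^n$ in \cite{Dar}, and $d\ge(\sqrt n\,\log n)^n$ in the article \cite{MT} of Merker and Ta. B\'erczi and Kirwan \cite{BK} reached:
\begin{equation}\label{BK}
d\,\ge\,16\,(n-1)^3\,(5n-1),
\end{equation}
and Cadorel \cite{Cad} found another proof of a polynomial bound. Recently, Guo, Hou and Xie settled the case of surfaces \cite{GHX2}, and showed in \cite{GHX1} that for large $n$, Lebesgue almost every hypersurface of degree $\ge2n-2$ is Kobayashi-hyperbolic. Below this degree, $X$ always contains lines. They ask \cite[\S1.8]{GHX1} whether entire curves are algebraically degenerate for almost every $X$ when $n+2\le d\le2n-3$. Theorem~\ref{main} answers positively, and on a Zariski open set, for all but $O(\sqrt n)$ of these degrees.

The proof yields a more precise statement.

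\begin{Theorem}\label{precise}
For $X$ as in Theorem~\ref{main}, there is a proper subvariety $W\subset X$ such that every entire curve $f\colon\C\to X$ has at least one of the two properties:

\smallskip\noindent{\bf (1)} $f(\C)\subset W$;

\smallskip\noindent{\bf (2)} the Zariski closure of $f(\C)$ has dimension $<n^{2/3}$.
\end{Theorem}

This falls short of the full conjecture in three respects. The degrees between $n+2$ and $n+C\sqrt n$ are not reached. The curves of type {\bf (2)} are not shown to lie in one common subvariety, as they do under \eqref{BK}. Complements $\P^n\setminus X$ are not treated.

We shall show that a Zariski dense entire curve has to travel along a slowly moving algebraic curve of degree $\le\sqrt n$, which either lies in $X$ or meets $X$ in too few points. Several ingredients are borrowed. The bundles of forms vanishing at a point come from Ein \cite{Ein} and Voisin \cite{Voi}. Adding variables to the equation is the idea of Riedl and Yang \cite{RY}. Our jet differentials are built from a Schur decomposition, as in \cite{Mer}, and from a law of large numbers, as in \cite{Dem}; the way we use them is dual to Siu's slanted vector fields. The Wronskian argument of Assertion~\ref{wronskian} is taken from \cite[\S2.1]{GHX1}.

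\section{Preliminary: Slopes and Heights}

Set $\kappa:=d-n-1$. Degrees satisfying \eqref{BK} are covered by \cite{BK}. Since the constant of Theorem~\ref{main} may be enlarged at the end, it suffices to prove Theorem~\ref{precise} when:
\begin{equation}\label{range}
\kappa\ge C\sqrt n,\qquad d\le n^5,\qquad n\ge n_0,
\end{equation}
where first $C$, then $n_0$, are large absolute constants. In particular $d/\kappa\le2\sqrt n/C$.

Let $S_j$ be the space of forms of degree $j$ on $\P^n$, and let $\mathcal X\subset S_d\times\P^n$ be the universal hypersurface. Consider the pairs $(F,f)$ in which $f$ is an entire curve in the smooth hypersurface $\{F=0\}$, with Zariski closure of dimension $\ge n^{2/3}$. It is enough to find a proper subvariety of $\mathcal X$ containing all of them. \emph{Assume there is none.} Then there is a sequence $(F_\iota,f_\iota)$ of such pairs, of which every proper $\Qb$-subvariety of $\mathcal X$ contains only finitely many.

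Fix a nonprincipal ultrafilter on the indices $\iota$. Among the differential polynomials over $\Qb$ in the coefficients of $F$ and the affine coordinates of $f$, those which vanish on almost all $(F_\iota,f_\iota)$ form a prime differential ideal. Let $\F$ be the fraction field of the quotient. We obtain a form $F$ over $\F$ with $F'=0$, and a point $x\in\P^n(\F)$ of $X:=\{F=0\}$, such that $(F,x)$ is a generic point of $\mathcal X$. Moreover:
\begin{equation}\label{pure}
\F\text{ is purely transcendental over }\Qb(F,x,\dots,x^{(i)})\qquad(\forall\,i\gg0).
\end{equation}
Indeed, differentiating algebraic equations shows that the derivatives of a transcendence basis of one step of this tower generate the next step, and the transcendence degrees of the steps stabilize.

\subsection*{Degrees}
A \emph{model} is a smooth projective $\Qb$-variety whose function field is embedded in $\F$. Almost every $(F_\iota,f_\iota)$ defines an entire curve $g_\iota$ in it. For a line bundle $L$ on a model, set, with Nevanlinna's characteristic functions:
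\[
\deg L:=\lim_\iota\,\lim_{\rho\to\infty}\frac{T_{g_\iota,L}(\rho)}{T_{f_\iota,\OO(1)}(\rho)}.
\]
The inner limit follows a fixed ultrafilter containing the complements of all sets of finite length. This degree is finite and compatible with pullback to higher models. By the First Main Theorem it is nonnegative on effective divisors. Hence, as in McQuillan's work \cite{McQ}, it is given on each model by a movable curve class \cite{BDPP}.

A \emph{bundle} is a vector bundle on some model, up to pullback. Its generic fibre is an $\F$-vector space, every subspace of which defines a subbundle on a high enough model. \emph{Morphisms} are allowed to have poles along effective divisors of degree $0$, and such divisors are neglected throughout. We write $S_j$ also for the trivial bundle, and $\OO(j)$ for the pullback of $\OO_{\P^n}(j)$ by $x$, which has degree $j$.

The curves $f_\iota$ are transcendental, so the lemma on the logarithmic derivative says: \emph{the jets of an $\F$-point of a smooth projective variety meet the divisor at infinity of the jet space in degree $0$.} The same holds for vertical jets in a smooth projective family over an open subset of $S_d$, the $F_\iota$ being constant. Thus vector bundles and their morphisms on such jet spaces give bundles and morphisms in our sense.

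\begin{Lemma}\label{slopes}
Every bundle $E$ has a Harder-Narasimhan filtration, and:
\[
\mu_{\max}(E_1\otimes E_2)\le\mu_{\max}(E_1)+\mu_{\max}(E_2).
\]
If all slopes of a subbundle $I\subset S_j$ are $>-\mu$, the same holds for $I+I'$, where $I'$ is obtained by differentiating coefficients.
\end{Lemma}

\begin{proof}
Degrees of subbundles are bounded above and supermodular. Take the concave envelope of the pairs (rank, degree). Two subbundles close enough to one of its vertices coincide, for otherwise their sum and intersection would violate concavity. So the vertices are attained, and they give the filtration. A subbundle of $E_1\otimes E_2$ lives on one model, where the inequality is the tensor product theorem for movable classes \cite{GKP}. Lastly, $P\mapsto P'$ induces a morphism $I\to S_j/I$, namely the $1$-jet of $I$ in the Grassmannian, and its image is $(I+I')/I$.
\end{proof}

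We denote by $E^{>-\mu}$ the part of $E$ of slopes $>-\mu$. Morphisms respect these parts.

\subsection*{Heights}
The \emph{height} of a subspace $U$ of a trivial bundle is $h(U):=-\deg U\ge0$. The height of a point or of a polynomial is that of the line it spans, and the height of an effective cycle in $\P^n_\F$ is that of its Chow form. Thus $h(x)=1$ and $h(F)=0$. The usual rules for heights over function fields apply:
\begin{itemize}
\item heights add under products of polynomials, and do not increase under linear maps defined over $\Qb$;
\item the evaluations of forms of degree $e$ at the points of a $0$-cycle $R$ span a space of height $\le e\,h(R)$;
\item if a curve $\Gamma$ meets $X$ properly, then $h(\Gamma\cdot X)\le d\,h(\Gamma)$.
\end{itemize}

Call $u\in\Qb^N$ \emph{general} when each of its coordinates is chosen outside a finite set depending on the preceding ones. Write $\gcd$ for the divisor of common zeros of sections, on a model where it is a divisor.

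\begin{Lemma}\label{general}
Let $\sigma_1(u),\dots,\sigma_p(u)$ be polynomials without common factor over $\F$, whose coefficients are sections of line bundles having all together no common zero. Given $\varepsilon>0$, one has $\deg\gcd\big(\sigma_1(u),\dots,\sigma_p(u)\big)<\varepsilon$ for general $u$.
\end{Lemma}

\begin{proof}
Specialize only $u_1$, and let $\Delta(u_1)$ be the gcd of the coefficients with respect to the other variables. These are coprime polynomials in $u_1$, say of degrees $\le e$, so elimination gives a fixed divisor $\Delta\ge\Delta(u_1)$. At any point, at most $e$ values of $u_1$ annihilate all of them. Hence $\sum_{u_1}\deg\Delta(u_1)\le e\deg\Delta$. For all but finitely many $u_1$, the degree of $\Delta(u_1)$ is therefore $<\varepsilon/N$, and the specialized polynomials still have no common factor. Divide by $\Delta(u_1)$ and go on.
\end{proof}

For instance, if $\sigma$ is a nonzero section, then $\deg\gcd(\sigma,\ell(x))<\varepsilon$ for a general linear form $\ell$. Now introduce:
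\[
M_j:=\ker\big(S_j\to\OO(j)\big),\qquad M_j^\ell:=M_j/\ell M_{j-1}.
\]
Their degrees are $-j$ and $-1$. Their slopes are $\le0$, because $M_j^\ell$ injects in the trivial bundle $S_j/\ell S_{j-1}$, which has the same rank. Since $M_{j+1}=S_1M_j$, the number $\mu_{\min}(M^\ell_j)$ is nondecreasing in $j$.

\begin{Terminology}
Say that $x$ is \emph{$(\mu,J)$-unstable} if, for general $\ell$:
\[
\mu_{\min}(M_j^\ell)\le-\mu\qquad(1\le j\le J).
\]
\end{Terminology}

\section{End of Proof of Theorem~\ref{precise}}

We admit two propositions, established in the remaining sections. Set $j_0:=\lceil7\sqrt n\,\rceil$.

\begin{Proposition}\label{unstable}
There is an absolute constant $C_1\ge1$ with the following property. Let $\Lambda\subset\P^n_\F$ be a linear space of dimension $r\le\sqrt n$ through $x$, let $j_0<a<d$ be an integer, and set:
\[
\nu:=n+a-1+r(n-r),\qquad K:=d-a-r-1-n\,h(\Lambda).
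\]
Assume that $K\ge C_1d/\sqrt n$, and that either $r=0$ or $\nu\,h(\Lambda)\le d$. Then $x$ is $\big(\frac K{C_1\nu},\,a-j_0\big)$-unstable.
\end{Proposition}

\begin{Proposition}\label{curve}
Suppose that $x$ is $(\mu,J)$-unstable, and set $\delta_\mu:=\lceil1/\mu\rceil$.

\smallskip\noindent{\bf (1)} If $J\ge4\delta_\mu$, then $x$ lies on an $\F$-irreducible curve $\Gamma\subset\P^n_\F$ of degree $\le\delta_\mu$ with $(J-2\delta_\mu)\,h(\Gamma)\le1$.

\smallskip\noindent{\bf (2)} If $x$ lies on an $\F$-irreducible curve $\Gamma$ of degree $\delta$ with $h(\Gamma)<\mu$, and if $J\ge2\delta+2\delta_\mu$, then $(J-2\delta)\,h(\Gamma)\le1$.
\end{Proposition}

\begin{proof}[End of proof of Theorem~\ref{precise}]
We apply Proposition~\ref{unstable} three times. Each time $K\ge\kappa/20$, which exceeds $C_1d/\sqrt n$ by \eqref{range}.

Firstly, take $\Lambda=\{x\}$ and $a=\lfloor\kappa/2\rfloor$. Then $K\ge\kappa/2$ and $\nu\le d$, so Proposition~\ref{curve}~{\bf (1)} gives a curve $\Gamma\ni x$ whose degree $\delta$ and height satisfy:
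\[
\delta\le\Big\lceil\frac{2C_1d}{\kappa}\Big\rceil\le\min\Big(\sqrt n,\frac{\kappa}{1000\,C_1}\Big),\qquad h(\Gamma)\le\frac4\kappa .
\]
From now on, let $\Lambda$ be the linear span of $\Gamma$. All geometric components of $\Gamma$ pass through $x$, so $r\le\delta$ and $\nu\le3\delta d$. Two general hyperplane sections of $\Gamma$ span $\Lambda$, so $h(\Lambda)\le2h(\Gamma)$. In particular $\nu\,h(\Lambda)\le d$.

Secondly, take $a=\lfloor d/2\rfloor$. Then $K\ge d/3$ and $\mu\ge\frac1{9C_1\delta}>h(\Gamma)$. Proposition~\ref{curve}~{\bf (2)} gives $h(\Gamma)\le3/d$.

Thirdly, take $a=d-\lceil\kappa/10\rceil$. Then $K\ge\kappa/20$ and $\mu\ge10/d>h(\Gamma)$. Since $\lceil\kappa/10\rceil+j_0+2\delta\le\kappa/8$, the same proposition gives:
\begin{equation}\label{sharp}
\big(d-\kappa/8\big)\,h(\Gamma)\le1 .
\end{equation}

The point $x$ is generic in $X$. So each geometric component $\Gamma_i$ of $\Gamma$, of geometric genus $g_i$, is the generic member of a family of curves whose union has closure containing $X$. If $\Gamma\subset X$, the normal sheaves in $X$ are generically generated, whence:
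\[
\kappa\,\delta=K_X\cdot\Gamma\le\sum(2g_i-2)\le\delta^2,
\]
which is false. So $\Gamma\not\subset X$, and these families cover $\P^n$. Write $\Gamma\cdot X=[x]+R$, and let $q$ be the number of distinct geometric points of $R$. The normalization of $\Gamma$ has at most $q+1+\delta^2$ points over $X$. The logarithmic normal sheaves being generically generated, we get:
\begin{equation}\label{adjunction}
\kappa\,\delta=(K_{\P^n}+X)\cdot\Gamma\le q+1+2\delta^2 .
\end{equation}

It remains to majorize $q$. We have $1+h(R)\le d\,h(\Gamma)$. Hence $h(\Gamma)>0$, and by \eqref{sharp}:
\[
h(R)\le\frac\kappa8\,h(\Gamma).
\]
A general projection to $\P^2$ is injective on the support of $R$, and sends $\Gamma$ birationally onto a curve $\{Q=0\}$ with $h(Q)\ge h(\Gamma)/2$; see \eqref{phi} below. Suppose $\delta\le e<q/\delta$. By B\'ezout, the ternary forms of degree $e$ vanishing at the $q$ image points are exactly the multiples of $Q$. This space has the same height as its annihilator, so:
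\[
\binom{e-\delta+2}{2}\,h(Q)\le e\,h(R).
\]
Therefore $(e-\delta)^2\le e\,\kappa/2$, which forces $e\le\kappa/2+2\delta$. We conclude that $q\le\delta\,(\kappa/2+2\delta+1)$. Then \eqref{adjunction} gives $\kappa\le8\delta+4$, a contradiction.
\end{proof}

\section{From Unstable Hyperplane Sections to Algebraic Curves}

We prove Proposition~\ref{curve}. For general $\ell$, view the spaces $I_j^\ell:=(M_j^\ell)^{>-\mu}$ inside $S_j/\ell S_{j-1}$. They form a homogeneous ideal of the hyperplane $\{\ell=0\}$. As $M_j^\ell$ has degree $-1$ and slopes $\le0$:
\[
h(I_j^\ell)\le1,\qquad 1\le\operatorname{codim}I_j^\ell\le\delta_\mu\qquad(1\le j\le J).
\]
Recall the theorems of Macaulay and Gotzmann \cite{Green}. If a homogeneous ideal has codimension $c\le j$ in degree $j$, it has codimension $\le c$ in degree $j+1$. If equality holds, its part of degree $j$ is that of the ideal of a finite scheme of length $c$. Consequently:

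\smallskip\noindent$(\ast)$ \emph{among any $\delta_\mu$ consecutive degrees in $[\delta_\mu,J-1]$, there is one, $j$, for which $I_j^\ell$ consists of all the forms vanishing on some nonempty finite scheme $\Xi\subset\{\ell=0\}$ of length $\le\delta_\mu$.}

\smallskip
Let $\Gamma\ni x$ be an $\F$-irreducible curve. Spread out over a model, it dominates $\P^n$, because $x$ is a generic point of $\P^n$ over $\Qb$. By Bertini's theorem and \eqref{pure}, \emph{a general section $\Gamma\cap\{\ell=0\}$ is reduced and $\F$-irreducible.} Its projection to a line has equation $\varphi(T):=\mathrm{Chow}_\Gamma(\ell,\ell_1+T\ell_2)$. Lemma~\ref{general}, applied to the coefficients of $\varphi$, gives for general $\ell,\ell_1,\ell_2$:
\begin{equation}\label{phi}
h(\Gamma)-\varepsilon\le h(\varphi)\le h(Q)\le h(\Gamma),
\end{equation}
where $Q$ is the equation of the image of $\Gamma$ under $(\ell:\ell_1:\ell_2)$.

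\begin{Assertion}\label{wronskian}
If $I_j^\ell$ has codimension $c$ and vanishes on $\Gamma\cap\{\ell=0\}$, then $(j-c)\,h(\varphi)\le1$.
\end{Assertion}

\begin{proof}
Apply the functionals annihilating $I_j^\ell$ to $(\ell_1+T\ell_2)^j$. We obtain a space of polynomials in $T$ of dimension $\le c$ and height $\le1$. Over $\overline\F$, it contains the $j$-th power of each of the distinct linear factors of $\varphi$. So its Wronskian, which is nonzero and has height $\le1$, is divisible by $\varphi^{j-c}$.
\end{proof}

Below, only finitely many curves $\Gamma$ can occur, independently of $\ell$. So we may let $\varepsilon\to0$ in \eqref{phi}, and replace $h(\varphi)$ by $h(\Gamma)$ in the conclusion.

\begin{proof}[Proof of Proposition~\ref{curve}~{\bf (1)}]
For $J-\delta_\mu\le j<J$, let $Z_j\subset\P^n_\F$ be the scheme defined by $M_j^{>-\mu}$. It does not depend on $\ell$, and it imposes at most $1+j\delta_\mu$ conditions on $S_j$. A one-dimensional scheme of degree $\ge2\delta_\mu$ imposes at least:
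\[
\sum_{i=0}^j\min(i+1,2\delta_\mu)>1+j\delta_\mu
\]
conditions, as one sees by cutting with a hyperplane. Hence $\dim Z_j\le1$, and the curves of $Z_j$ have total degree $<2\delta_\mu$, with multiplicities. Multiplying equations of cones, we find a form $g_j$ of degree $e<2\delta_\mu$ with $g_j(x)\ne0$, which vanishes on the primary components of $Z_j$ supported on the curves \emph{not} containing $x$.

Choose $\ell$ general. It avoids the isolated and embedded points of these $Z_j$, and $\deg\gcd(g_j(x),\ell(x))<\mu$. Take $j$ in the above range and $\Xi$ as in $(\ast)$. Since $M_j^{>-\mu}$ maps into $I_j^\ell$, the scheme $\Xi$ is contained in $Z_j$.

We claim that $\Xi$ meets a curve $\Gamma\subset Z_j$ passing through $x$. Otherwise $g_j$ vanishes on $\Xi$, so $g_jM_{j-e}$ maps to zero in $V:=M_j^\ell/I_j^\ell$. Push out $S_j$ along $M_j\to V$:
\[
0\longrightarrow V\longrightarrow V^+\longrightarrow\OO(j)\longrightarrow0 .
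\]
The images of $\ell S_{j-1}$ and of $g_jS_{j-e}$ in $V^+$ both have rank one, and both contain the nonzero image of $\ell g_jS_{j-e-1}$. So they span the same line subbundle $\LL$. The divisor $\Delta$ of $\LL\to\OO(j)$ is then at most $\gcd(g_j(x),\ell(x))$, whence:
\[
\deg(V^+/\LL)=\deg V+\deg\Delta<-\mu+\mu=0.
\]
This is absurd for a quotient of the trivial bundle $S_j$, and the claim follows.

By irreducibility, $\Xi$ contains all of $\Gamma\cap\{\ell=0\}$. So $\deg\Gamma\le\delta_\mu$, and Assertion~\ref{wronskian} concludes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{curve}~{\bf (2)}]
The cones $Q(\ell,\ell_1,\ell_2)\in M_\delta$ have height $<\mu$, so they belong to $I_\delta^\ell$. As $\ell_1,\ell_2$ vary, they cut out the reduced scheme $\Gamma\cap\{\ell=0\}$. Apply $(\ast)$ in a degree between $\delta+\delta_\mu$ and $\delta+2\delta_\mu-1$. By irreducibility, $\Xi=\Gamma\cap\{\ell=0\}$. Hence $I^\ell_{J-\delta}$ contains all forms vanishing on $\Xi$. Any other element of $I^\ell_{J-\delta}$ would be invertible on $\Xi$, and after multiplication by $S_\delta$ we would get $\operatorname{codim}I_J^\ell=0$. So there is no other, and Assertion~\ref{wronskian} applies with $j=J-\delta$ and $c=\delta$.
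\end{proof}

\section{From Jet Differentials to Unstable Hyperplane Sections}\label{jets}

Let $\Lambda,a,\nu,K$ be as in Proposition~\ref{unstable}, and set:
\[
b:=d-a,\qquad\mu:=\frac K{C_1\nu},\qquad k:=\big\lfloor n^{\sqrt n}\big\rfloor .
\]
Note that $\nu\le n^6$ and $\mu\ge n^{-6}$.

For $P\in S_j$, let $P^{[i]}$ be the $i$-th derivative of $P(x)$, computed with the coefficients of $P$ frozen. Let $M_j^{(i)}\subset S_j$ be defined by $P^{[0]}=\dots=P^{[i-1]}=0$. Then $P\mapsto P^{[i]}$ is a morphism $M_j^{(i)}\to\OO(j)$. Introduce:
\[
\PP_i:=\big(M_{j_0}^{(i)}\big)^{>-\mu}.
\]

\begin{Lemma}
For $0\le i\le k$, the morphism $\PP_i\to\OO(j_0)$ is nonzero.
\end{Lemma}

\begin{proof}
Otherwise $\PP_i\subset M^{(i+1)}_{j_0}$, hence $\PP_i'\subset M^{(i)}_{j_0}$, and then $\PP_i'\subset\PP_i$ by Lemma~\ref{slopes}. So $\PP_i$ has a basis of forms with constant coefficients, and these vanish on almost all curves $f_\iota$. But $M^{(i)}_{j_0}$ has codimension $\le i$ and degree $\ge-ij_0$, so that:
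\[
\operatorname{codim}\PP_i\le k\,(1+j_0/\mu)<\big(n^{2/3}/j_0\big)^{j_0}.
\]
A variety of dimension $e\ge n^{2/3}$ imposes at least $\binom{e+j_0}{j_0}$ conditions on $S_{j_0}$, which is more.
\end{proof}

Let $\Delta_i$ be the divisor of zeros of this morphism. For general $\ell$, then general $\ell'$, Lemma~\ref{general} gives:
\begin{equation}\label{gcds}
d\,\deg\gcd(\Delta_i,\ell(x))<\mu\quad(0\le i\le k),\qquad d\,\deg\gcd(\ell(x),\ell'(x))<\mu .
\end{equation}

\subsection*{An auxiliary variety}
Add variables $y_0,\dots,y_{a-1}$, and set:
\[
\widetilde F:=F+\sum_{u=0}^{a-1}y_u\,\ell^{\,d-1-u}\,\ell'^{\,u}+F_2,
\]
where $F_2$ is a fixed general form of degree $d$ over $\Qb$, of order $\ge2$ in $y$. Blow up $\P^{n+a}$ so that its projection to $\P^n$ becomes a morphism, and let $\widetilde X$ be the preimage of $\{\widetilde F=0\}$. By Bertini it is smooth for generic $F$, because it is smooth along the base locus $\{y=F=0\}$. Let $\Fl\to\P^n$ be the variety of pairs consisting of a point and an $r$-plane through it, and introduce:
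\[
\pi\colon\ Y:=\widetilde X\times_{\P^n}\Fl\longrightarrow\widetilde X .
\]
The base has dimension $\nu_1:=n+a-1$, and the fibres are Grassmannians of dimension $\nu_2:=r(n-r)$. So $\dim Y=\nu$. Let $\widetilde H$, $H$ and $G$ be the hyperplane classes of $\P^{n+a}$, of $\P^n$, and the Pl\"ucker class. The class $A:=\widetilde H+H$ is very ample on $\widetilde X$, and:
\[
K_{\widetilde X}=(d-a-1)\widetilde H-nH,\qquad K_{Y/\widetilde X}=(n-r)H-nG .
\]
At the point $(x,\,y=0,\,\Lambda)\in Y(\F)$, we have $\deg A=2$, $\deg G=h(\Lambda)$ and $\deg K_Y=K$.

For a constant $c$ and a large integer $w$, set:
\[
t:=\lfloor w(\log k-c\log n)\rfloor,\qquad s_1:=\lceil5cw\nu_1\log n\rceil,\qquad s_2:=\lceil5cw\nu\log n\rceil,
\]
except that $s_2:=0$ when $r=0$, and:
\[
L:=t\,K_Y-s_1A-s_2G .
\]

\begin{Proposition}\label{existence}
There are absolute constants $c,c_1$ such that, for $w$ large and for every point of the space $J_kY$ of $k$-jets of curves, some section of $L^{-1}$ on $J_kY$ has multiplicity $\le c_1w\,\nu\log k$ at this point.
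\end{Proposition}

This will be proved in Sections~\ref{shapes} and~\ref{final}.

\begin{proof}[Proof of Proposition~\ref{unstable}]
Let $F$ vary in an open subset of $S_d$ over which the $Y$ form a smooth family, and over which the above sections extend. Let $\mathcal J_i$ be the total space of vertical $i$-jets of this family. Let $T_i$ be its tangent bundle at the $i$-jet of $(x,0,\Lambda)$, and $T_{-1}:=S_d$.

Some section of $L^{-1}$ on $\mathcal J_k$ has multiplicity $e\le c_1w\nu\log k$ at our jet. Its leading form is a nonzero morphism $L\to\operatorname{Sym}^eT_k^*$. On the other hand, when $C_1$ is large:
\[
\deg L\ge tK-26\,c\,w\,d\log n\ge\tfrac14\,wK\log k .
\]
Lemma~\ref{slopes} yields $\mu_{\max}(T_k^*)\ge K/(4c_1\nu)\ge2\mu$.

Take the least $i\ge0$ such that $T_i$ has a nonzero quotient $N$ with all slopes $\le-2\mu$. By minimality, the kernel $T_Y$ of $T_i\to T_{i-1}$ maps nontrivially to $N$. Dropping the last of the $i+1$ equations of $\mathcal J_i$ gives an extension $T_i^+$ of $\OO(d)$ by $T_i$, which we push out:
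\[
0\longrightarrow N\longrightarrow N^+\longrightarrow\OO(d)\longrightarrow0 .
\]
Two kinds of tangent vectors lie in $T_i^+$.
\begin{itemize}
\item Variations of the $i$-th derivative alone. They form the globally generated bundle $T_{\Fl}\oplus\OO(1)^a\supset T_Y$, mapped to $\OO(d)$ by $d\widetilde F$.
\item Variations of $F$ by forms $P\in M_d^{(i)}$, mapped to $P^{[i]}$.
\end{itemize}

The sections $\ell'\partial_{y_u}-\ell\,\partial_{y_{u+1}}$ of $\OO(1)^a$ are killed by $d\widetilde F$. They give sections of the negative bundle $N$, which vanish. Therefore the image of $\OO(1)^a$ spans a line subbundle $\LL\subset N^+$. The divisor $\Delta$ of $\LL\to\OO(d)$ satisfies:
\begin{equation}\label{Delta}
\Delta\le b\,\operatorname{div}\ell(x)+a\gcd(\ell(x),\ell'(x))\le d\,\operatorname{div}\ell(x).
\end{equation}
Also, $T_{\Fl}\oplus\OO(1)^a$ maps nontrivially to $N^+/\LL\subset N(\Delta)$. This forces:
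\begin{equation}\label{nonsplit}
\deg\Delta\ge2\mu .
\end{equation}

Next, with $D:=d-j_0$, multiplication gives a morphism:
\[
\psi\colon\ \PP_i\otimes S_D\longrightarrow M_d^{(i)}\longrightarrow N^+,
\]
lifting $P\otimes Q\mapsto P^{[i]}\,Q(x)$. Restrict it to $\PP_i\otimes\ell^bS_{D-b}$ and project to $N$ along $\LL$. By \eqref{Delta} and \eqref{gcds}, the result has poles of degree $<\mu$. So it vanishes, since the slopes of $\PP_i$ are $>-\mu$. Thus:
\[
\psi\big(\PP_i\otimes\ell^bS_{D-b}\big)\subset\LL,
\]
and $\psi$ induces a morphism $\PP_i\otimes\big(M_D/\ell^bM_{D-b}\big)\to N$.

This morphism is not zero. Otherwise, as $S_D=M_D+\ell^bS_{D-b}$ over $\F$, the whole image of $\psi$ would lie in $\LL$. This would give $\Delta\le\Delta_i$, and then $\deg\Delta<\mu$ by \eqref{Delta} and \eqref{gcds}, against \eqref{nonsplit}.

Consequently $\mu_{\min}(M_D/\ell^bM_{D-b})\le-\mu$. But this bundle is filtered by the $M_j^\ell$ with $a-j_0<j\le D$. One of them has $\mu_{\min}\le-\mu$, hence so have all $M_j^\ell$ with $j\le a-j_0$.
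\end{proof}

\section{Shapes of Typical Jet Monomials}\label{shapes}

Let $E$ be the bundle on $Y$ of jet differentials of order $k$ and weighted degree $\le m:=\nu kw$. Its local monomials are indexed by the matrices:
\[
\gamma=(\gamma_{iu})\in\mathbb N^{k\times\nu},\qquad\sum i\,\gamma_{iu}\le m .
\]
Split $\gamma$ into $\gamma^1$ and $\gamma^2$, with $\nu_1$ and $\nu_2$ columns, and write $|\gamma|$ for the sum of the entries. Filter $E$ by the weighted degree, then by the degrees in the derivatives of orders $k,k-1,\dots,1$, then by means of $\pi^*\Omega_{\widetilde X}\subset\Omega_Y$. After decomposition into Schur functors, the graded pieces of $E\otimes L^{-1}$ are the bundles:
\begin{equation}\label{pieces}
B=S^{\lambda^1}\Omega_{\widetilde X}\otimes S^{\lambda^2}\Omega_{Y/\widetilde X}\otimes L^{-1}.
\end{equation}
By the Robinson-Schensted-Knuth correspondence, each piece accounts for exactly $\rk B$ matrices $\gamma$, with prescribed row sums in $\gamma^1$ and $\gamma^2$, such that $\gamma^1$ and $\gamma^2$ have shapes $\lambda^1$ and $\lambda^2$.

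\begin{Terminology}
Call $\gamma^1$ \emph{typical} if:
\[
\lambda^1_{\nu_1}>t+\nu,\qquad|\gamma^1|\le w\,(\nu_1\log k+c\,\nu_1\log n).
\]
Call $\gamma^2$ \emph{typical} if $r=0$, or else if:
\[
\lambda^2_{\nu_2}>t+\nu,\qquad|\gamma^2|\le w\,(\nu_2\log k+c\,\nu\log n),
\]
and its weighted degree is $\nu_2kw$ up to a relative error $n^{-20}$.
\end{Terminology}

\begin{Lemma}\label{typical}
For every constant $c_0$, there is a constant $c$ such that, for $n$ large and then $w$ large:

\smallskip\noindent{\bf (1)} for each typical $\gamma^2$, the mean over $\gamma^1$ of $\mathbf 1_{\{\gamma^1\text{ atypical}\}}\,(1+|\gamma^1|/w)^{\nu_1}$ is $\le n^{-c_0\nu_1}$;

\smallskip\noindent{\bf (2)} the mean over $\gamma$ of $\mathbf 1_{\{\gamma^2\text{ atypical}\}}\,(1+|\gamma|/w)^{\nu}$ is $\le n^{-c_0\nu}$.
\end{Lemma}

\begin{proof}
Both means are over the lattice points of a simplex. As $w\to\infty$, the law of $(\gamma_{iu}/w)$ tends to that of $(\theta\,\xi_{iu}/i)$, where the $\xi_{iu}$ are independent standard exponential variables, and where $\theta$ normalizes their sum. In both cases $|\theta-1|\le n^{-10}$ outside an event of probability $\le\exp(-n^{20})$. The condition on the weighted degree of $\gamma^2$ also fails with at most this probability. Such events are negligible, since $(1+|\gamma|/w)^\nu\le(2\nu k)^\nu\le\exp(n^8)$.

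Consider either block, with $v$ columns and shape $\lambda$. Cut the rows $n^{50}\le i\le k$ into $p$ consecutive groups on each of which $\sum1/i$ lies between $1/v$ and $1/v+n^{-50}$, discarding the remainder. Then $p\ge v\,(\log k-51\log n)$. A sum of independent nonnegative variables with second moments totalling $\sigma^2$ falls $\eta$ below its mean with probability $\le e^{-\eta^2/2\sigma^2}$. So outside a negligible event, the entries in each group and each column add up to at least:
\[
z:=\big\lfloor(1-3n^{-10})\,w/v\big\rfloor .
\]
Take $v$ consecutive groups, and use in them the columns $v,v-1,\dots,1$ respectively. This gives $z$ strictly decreasing subsequences of length $v$ in the word of the matrix. The $p-v+1$ choices of groups give disjoint subsequences. By Greene's theorem \cite{Greene}, the first $e$ columns of $\lambda$ contain as many boxes as the largest union of $e$ strictly decreasing subsequences. Hence:
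\[
\lambda_v\ge(p-v+1)\,z\ge w\,(\log k-52\log n),
\]
which exceeds $t+\nu$ when $c\ge53$.

It remains to control $\Sigma:=\sum\xi_{iu}/i$, summed over $v$ columns. We have:
\[
\mathbb E\,e^{\Sigma/2}=\prod_{i\le k}\Big(1-\frac1{2i}\Big)^{-v}\le k^{v/2}e^{2v},
\]
whence:
\[
\mathrm{Prob}\,(\Sigma>v\log k+\eta)\le e^{2v-\eta/2}.
\]
So the two conditions on $|\gamma^1|$ and $|\gamma^2|$ fail with probabilities $\le n^{-c\nu_1/3}$ and $\le n^{-c\nu/3}$. The same tail bound shows that the squares of the two weights have means $\le n^{20\nu_1}$ and $\le n^{20\nu}$. The Cauchy-Schwarz inequality concludes.
\end{proof}

\section{Final Estimations}\label{final}

In this section, all implied constants are absolute and independent of $c$, provided $n$ is large.

\begin{proof}[Proof of Proposition~\ref{existence}]
The bundles:
\[
\QQ_1:=\Omega_{\widetilde X}(2A),\qquad\QQ_2:=\Omega_{Y/\widetilde X}(2G)
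\]
are globally generated, and $\det\QQ_1+\det\QQ_2-K_Y$ is ample. Call \emph{standard} a bundle $S^{\alpha}\QQ_1\otimes S^{\beta}\QQ_2\otimes(\text{nef line bundle})$ with $\alpha_{\nu_1}>\nu_1$ and $\beta_{\nu_2}>\nu_2$. By Kodaira's theorem on the associated flag bundle, a standard bundle has no higher cohomology, either on $Y$ or on the fibres of $\pi$. Note also that $n^{6}A\pm K_{\widetilde X}$ are very ample, and that:
\[
A^{\nu_1}\le n^{O(\nu_1)},\qquad(A+G)^\nu\le n^{O(\nu)} .
\]

Fix a $k$-jet, lying over a point $o\in\widetilde X$. Let $Y_w\subset Y$ be the preimage of the $w$-th infinitesimal neighborhood of $o$. We sort the pieces \eqref{pieces} into three types.

\smallskip\noindent$\bullet$ \emph{Both $\gamma^1$ and $\gamma^2$ are typical.} Then:
\[
B=S^{\lambda^1-t}\QQ_1\,(e_1A)\otimes B_2,\qquad B_2:=S^{\lambda^2-t}\,\Omega_{Y/\widetilde X}\,(s_2G)=S^{\lambda^2-t}\QQ_2\,(e_2G),
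\]
where $e_i:=s_i-2(|\lambda^i|-\nu_it)\ge w+\nu$; when $r=0$, simply $B_2=\OO$. Put $\VV:=\pi_*B_2$. On a fibre, $B_2$ generates $w$-jets, so:
\begin{equation}\label{rankV}
\rk\VV\ge\binom{w+\nu_2}{\nu_2}\,\rk B_2 .
\end{equation}
By the vanishing above, $\pi_*B\,(-wA)$ is $0$-regular with respect to $A$, hence globally generated. So $H^1(Y,B)=0$, and $H^0(Y,B)$ surjects onto $H^0(Y_w,B)$, whose dimension is:
\[
\binom{w+\nu_1}{\nu_1}\,\rk S^{\lambda^1}\QQ_1\cdot\rk\VV .
\]
Let $\Theta$ be the sum of these dimensions over all pieces of this type.

\smallskip\noindent$\bullet$ \emph{Only $\gamma^2$ is typical.} Put $u:=n^{O(1)}(w+|\lambda^1|)$. We can choose a general very ample divisor $Z\subset\widetilde X$, with $uA-Z$ ample, such that $B(\pi^*Z)$ is the standard bundle $S^{\lambda^1+\nu_1+1}\QQ_1(eA)\otimes B_2$ for some $0\le e\le u$. Then:
\[
h^1(Y,B)\le h^0\big(Z,\ S^{\lambda^1+\nu_1+1}\QQ_1(eA)\otimes\VV\big).
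\]
A globally generated bundle $\QQ$ injects, as a sheaf, in $(\det\QQ)^{\oplus\rk\QQ}$. This applies to $\QQ_1$ and to $T_{\P^n}(-1)$. Moreover, $\VV$ comes from a homogeneous bundle on $\P^n$ whose weights are $\le n^{O(1)}w$ in absolute value, so it is filtered by twisted Schur functors of $T_{\P^n}(-1)$ of this size. Hence the bundle on the right is filtered by subsheaves of rank one of $\OO_Z(uA)$, after enlarging $u$. Since $h^0(Z,uA)\le u^{\nu_1}A^{\nu_1}+\nu_1$, we obtain:
\[
h^1(Y,B)+h^0(Y_w,B)\le n^{O(\nu_1)}\,(w+|\lambda^1|)^{\nu_1}\,\rk S^{\lambda^1}\QQ_1\cdot\rk\VV .
\]
The bundle $\VV$ depends only on $\gamma^2$. So by Lemma~\ref{typical}~{\bf (1)} with $c_0$ large, these numbers add up to less than $\Theta/3$.

\smallskip\noindent$\bullet$ \emph{$\gamma^2$ is atypical.} The same argument, with a divisor on $Y$ and with $A+G$ in place of $A$, gives:
\[
h^1(Y,B)+h^0(Y_w,B)\le n^{O(\nu)}\,(w+|\lambda^1|+|\lambda^2|)^{\nu}\,\rk B .
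\]
By \eqref{rankV}, $\Theta\ge\frac14\,w^\nu\rk E\big/(\nu_1!\,\nu_2!)$. So by Lemma~\ref{typical}~{\bf (2)}, these numbers too add up to less than $\Theta/3$.

\smallskip
Let $\mathcal I$ be the ideal of $Y_w$. The image of $H^0(Y,E\otimes L^{-1})$ in $H^0(Y_w,E\otimes L^{-1})$ has dimension at least:
\[
\sum_B\Big(h^0(Y,B)-h^1(Y,B)-h^0(Y,B\otimes\mathcal I)\Big)\ \ge\ \Theta-\sum_Bh^1(Y,B).
\]
This exceeds the sum of the $h^0(Y_w,B)$ over the pieces of the last two types. Hence there is a global section $\Phi$ whose restriction to $Y_w$ is nonzero, with leading graded component in a piece $B$ of the first type.

We finally bound the multiplicity of $\Phi$ at our jet. The leading component vanishes to order $\le w$ along the fibre $\pi^{-1}(o)$, and its initial coefficient is a nonzero section of a sum of copies of $B_2$ on this Grassmannian. The lines of an affine chart are rational curves of degree $\le r$, on which the cotangent bundle has only summands of degree $\le0$. So a nonzero section of $B_2$ vanishes to order $\le r\,s_2$ at any point.

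The leading component multiplies jet monomials of ordinary degree $|\lambda^1|+|\lambda^2|$. These have maximal weighted degree in $\Phi|_{Y_w}$, so their coefficients do not change when the jet coordinates are recentered at our jet. The multiplicity of $\Phi$ is therefore at most:
\[
w+r\,s_2+|\lambda^1|+|\lambda^2|\ \le\ c_1\,w\,\nu\log k,
\]
because $r\log n\le2\log k$. This proves Proposition~\ref{existence}, and completes the proof of Theorems~\ref{main} and~\ref{precise}.
\end{proof}

\end{document}
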